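\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\XX{\mathcal{X}}
\def\F{\mathcal{F}}
\def\ee{\mathbf{e}}
\def\PE{\mathbf{P}}
\def\EE{\mathbf{E}}
\def\PA{\overline{\mathbb{P}}}
\def\EA{\overline{\mathbb{E}}}
\def\ind{\mathbf{1}}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Ass}{Assumption}
\newtheorem{Def}{Definition}
\newtheorem*{key}{Key words}
\newtheorem*{ams}{A.M.S. Classification}

\begin{document}
\title{Extremal particles and ancestral lineages\\ for branching Markov chains in space-time environments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the rightmost individual of a branching Markov chain on the line whose reproduction law depends on both position and generation. In an arbitrary environment, under a crossing condition on the transition kernels, we prove a Lalley--Sellke representation: the early history acts on all extremal levels through a single random variable $W$. In a stationary environment with non-maximal speed, $W$ is positive and determines the ancestral lineage of the rightmost individual. We then treat branching random walks in an environment which is independent in time and mixing in space, for smooth log-concave steps with exponential tails. We prove that the maximum, centred at its quenched median, converges in law. The disorder is not assumed to be small. The limit is a randomly shifted Gumbel variable, read through an independent random change of scale.
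\end{abstract}
\begin{key} Branching Markov chains, Space-time random environment, Extremal particles, Directed polymers, Genealogies.
\end{key}
\begin{ams} 60J80, 60K37, 60G70, 60F05
\end{ams}

\section{Introduction}

Let $\XX$ be a Borel subset of $\R$, equipped with a $\sigma$-finite measure $dy$. An individual with trait $x\in\XX$ in generation $n$ has a random number $N(n,x)$ of children. Given this number, their traits are independent with density $p_n(x,\cdot)$. Distinct individuals reproduce independently, and all the data are measurable. We write $|w|$ for the generation of an individual $w$ and $X(w)$ for its trait, and we set
$$Z_n=\sum_{|w|=n}\delta_{X(w)},\qquad M_n=\max_{|w|=n}X(w).$$
This is a branching Markov chain in varying environment, as studied by Bansaye \cite{Ban}, with independent siblings. For monotone chains, \cite{Ban} obtains the local densities at the exponential scale and the first order of $M_n$. That paper ends by asking how extremal particles behave in models with inhomogeneity in time and space. We address this question at the level of limit laws.

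In a constant environment the answer is classical. There are constants $a_n$, a number $\theta>0$ and a random variable $W$ such that
\begin{equation}\label{LS}
\P(M_n-a_n\leq y)\longrightarrow \E\exp(-We^{-\theta y}).
\end{equation}
This is due to Bramson \cite{Bra} and Lalley and Sellke \cite{LS87} for branching Brownian motion. For branching random walks we refer to Bachmann \cite{Bac} for log-concave steps, and to A\"id\'ekon \cite{Aid} and \cite{BDZ} for the non-lattice case.

Several results are available when the environment depends on one variable. If it depends on time, Fang \cite{Fang} proved tightness around the median, and Mallein and Mi\l o\'s \cite{MM} and Kriechbaum \cite{Kr1} determined the centring in i.i.d.\ models. If it depends on space, Lalley and Sellke \cite{LS92} obtained limiting quantiles for branching diffusions, and the periodic case is treated in \cite{LTZ}. Tightness in random spatial media is proved in \cite{CDO,Kr2,CD}. Both \cite{Kr1} and \cite{Kr2} ask for convergence in law.

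When the environment is random in time \emph{and} space, the mean measure of $Z_n$ is the partition function of a directed polymer in dimension $1+1$. Growth rates and localisation are known \cite{CY,HY}. However, the proofs of \eqref{LS} in \cite{Aid,BDZ} need ballot estimates for the auxiliary walk, and we know of no such estimates for polymers. To our knowledge, neither a limit law for $M_n$ around its median nor a candidate for $W$ has been published in this setting.

In Section 2 we show that, in any environment satisfying a crossing condition, one variable $W$ serves for all extremal levels:
$$\P(M_n<a)\approx\E\exp(-c_n(a)W).$$
In Section 3 we prove that this holds uniformly in $a$, with $0<W<\infty$, for almost every realisation of a stationary environment. This covers Gaussian and nearest-neighbour steps, and it yields the limiting ancestral lineage of the rightmost individual. Section 4 contains the main result, Theorem \ref{main}. For a class of steps with exponential tails, and for $\mu_n$ the quenched median of $M_n$, the annealed law satisfies
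$$\PA(M_n-\mu_n\leq y)\longrightarrow \EA\exp\big(-We^{-B(y)}\big).$$
Here $W$ comes from the first generations. The random non-decreasing function $B$ is independent of $W$ and comes from the environment in the last generations.

No barrier estimate is used. We compare the steepness of solutions of the backward equation. This idea goes back to Kolmogorov, Petrovskii and Piskunov, and is used in \cite{Bac,LS92,Nad,CDO}. We also borrow the path-crossing and cocycle arguments familiar from Busemann functions \cite{BL,JR}, the inequality of Dekking and Host \cite{DH}, and the shear argument of Bakhtin and Dow \cite{BD}.

We close the introduction with some notation. The law of the population started from one individual with trait $x$ in generation $k$ is $\P_{k,x}$, and we call $(k,x)$ the \emph{start}. The $\sigma$-field $\F_n$ is generated by the population up to generation $n$, and events belong to $\F_\infty$. The constant $C$ may change from line to line.

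\section{Extremal particles in varying environment}

In this section the environment is deterministic and arbitrary, subject to the following condition.

\begin{Ass}\label{A1}
There are $C_0\geq1$ and $\delta>0$ such that, for all $n$ and $x$, $\E N(n,x)\leq C_0$ and $\P(N(n,x)\geq2)\geq\delta$. Moreover
\begin{equation}\label{cross}
p_n(x,y')\,p_n(x',y)\leq C_0\,p_n(x,y)\,p_n(x',y')\qquad(x\leq x',\ y\leq y').
\end{equation}
\end{Ass}

Condition \eqref{cross} is total positivity of order two \cite{Kar}, up to a constant. It holds when $p_n(x,y)$ is within constant factors of $q_n(y-f_n(x))$, with $q_n$ log-concave and $f_n$ non-decreasing. Examples are Gaussian autoregressive chains with non-negative coefficient, and walks on $\ZZ$ which are uniformly elliptic on an interval of steps. The simple random walk is of the latter kind in the coordinate $(x+n)/2$. The branching chain need not be monotone.

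\begin{Thm}\label{thm1}
Suppose that Assumption \ref{A1} holds, and let $\P=\P_{0,x_0}$ for some $x_0\in\XX$. There is a finite random variable $W\geq0$ with the following property. If $n_i\to\infty$ and $a_i\in\R$ are such that $Z_{n_i}([a_i,\infty))$ is tight, then there is a bounded sequence $c_i\geq0$ such that, for every event $\mathcal A$,
$$\P(M_{n_i}<a_i;\mathcal A)-\E\big(e^{-c_iW};\mathcal A\big)\longrightarrow0.$$
\end{Thm}

The point is that $W$ does not depend on $(n_i,a_i)$. Whatever the environment does at late times, it enters only through the number $c_i$.

\subsection{Marked individuals and the auxiliary chain}

For $f:\XX\to[0,1]$, set
$$P_nf(x)=\int p_n(x,y)f(y)dy,\qquad F_{n,x}(z)=1-\E(1-z)^{N(n,x)},\qquad G_nf(x)=F_{n,x}(P_nf(x)).$$
The function $F_{n,x}$ is increasing and concave, and vanishes at $0$. Hence $G_n$ is monotone and
\begin{equation}\label{sub}
G_n(1\wedge\lambda f)\leq\lambda G_nf\qquad(\lambda\geq1).
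\end{equation}
The functions $u^{n,a}_k(x)=\P_{k,x}(M_n\geq a)$ satisfy $u^{n,a}_k=G_ku^{n,a}_{k+1}$ for $k<n$.

\begin{Def}
A \emph{profile} is a sequence of measurable functions $u_k:\XX\to[0,1]$ such that $u_k=G_ku_{k+1}$ for all $k\geq0$. A \emph{front profile} is a pointwise limit of $u^{n_i,a_i}$, with $n_i\to\infty$.
\end{Def}

The map $G_k$ turns weak-$*$ convergence in $L^\infty(dy)$ into pointwise convergence. So every sequence $(n_i,a_i)$ with $n_i\to\infty$ has a subsequence which defines a front profile, and front profiles are profiles.

If $u$ is a profile, then $\prod_{|w|=n}(1-u_n(X(w)))$ is a bounded martingale. We denote its limit by $e^{-W^u}$, with $W^u\in[0,\infty]$. Let $W^u(w)$ be the same functional of the descendants of $w$. Then
\begin{equation}\label{add}
u_k(x)=1-\E_{k,x}e^{-W^u},\qquad W^u=\sum_{|w|=n}W^u(w).
\end{equation}
Conversely, a functional which is additive in this sense defines a profile by the first formula, and is recovered from it by martingale convergence. If $u^{n_i,a_i}\to u$, then
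\begin{equation}\label{stable}
\P_{k,x}(M_{n_i}<a_i;\mathcal A)\longrightarrow\E_{k,x}(e^{-W^u};\mathcal A).
\end{equation}
This follows from the branching property if $\mathcal A\in\F_j$ for some $j$, and by approximation in general.

Given a profile $u$ and $\F_n$, mark each individual $w$ of generation $n$ independently with probability $u_n(X(w))$, and mark the ancestors of the marked individuals. These markings are consistent in $n$, so they define a marking of the whole population. An individual is marked if and only if one of its children is. The number $S_n$ of marked individuals in generation $n$ is non-decreasing, and its limit is the number of marked rays.

If $u_k(x)>0$, condition the root to be marked and choose a marked child uniformly at each step. The traits $(Y_n)$ along this line form a Markov chain, the \emph{$u$-lineage}, with kernels
$$Q_n(x,dy)=\frac{p_n(x,y)u_{n+1}(y)}{P_nu_{n+1}(x)}\,dy.$$
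Since $u_n\leq C_0P_nu_{n+1}$, a marked individual at $(n,x)$ has at least two marked children with probability at least
\begin{equation}\label{split}
\delta\,(P_nu_{n+1}(x))^2/u_n(x)\geq\delta C_0^{-2}u_n(x).
\end{equation}
If $v\leq u$ is another profile, concavity of $F_{n,x}$ gives $Q_n(v_{n+1}/u_{n+1})\leq v_n/u_n$. Thus $(v_n/u_n)(Y_n)$ is a bounded supermartingale. All this applies to $u^{n,a}$ up to time $n$; the marked individuals are then those above $a$ in generation $n$ and their ancestors.

\begin{Lem}\label{marks}
Let $u$ be a profile and fix a start $(k,x)$. The following are equivalent: $W^u<\infty$ a.s.; $(Z_n(u_n))$ is tight; there are a.s.\ finitely many marked rays. We then say that $u$ is \emph{finite} at $(k,x)$. In this case, if $u_k(x)>0$:

(i) For uniformly bounded functions $\phi_n\geq0$, $\phi_n(Y_n)\to0$ in probability if and only if $Z_n(u_n\phi_n)\to0$ in probability.

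(ii) $\max_{|w|=n}u_n(X(w))\to0$ and $Z_n(u_n)\to W^u$ in probability.

(iii) For each tail event $H$ of the space of trait sequences, there is a profile $u^H\leq u$, not depending on the start, such that $(u^H_n/u_n)(Y_n)\to\ind_H(Y)$ a.s.
\end{Lem}

\begin{proof}
For $0\leq\phi_n\leq1$, let $\Phi_n$ be the sum of $\phi_n(X(w))$ over the marked individuals of generation $n$. Then
\begin{equation}\label{lap}
1-Z_n(u_n\phi_n)\leq\E(e^{-\Phi_n}\mid\F_n)\leq\exp(-Z_n(u_n\phi_n)/2).
\end{equation}
Taking for $\phi_n$ a small constant, we see that $(S_n)$ is tight if and only if $(Z_n(u_n))$ is. The latter holds if $W^u<\infty$ a.s. The converse will follow from (ii).

Assume that there are finitely many marked rays. Given the marked population, each of them is chosen as the lineage with probability at least some random $\pi>0$. When the root is marked, we have $\phi_n(Y_n)\leq\Phi_n$, and the conditional mean of $\phi_n(Y_n)$ is at least $\pi\Phi_n$. Together with \eqref{lap}, this proves (i).

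The lineage branches finitely many times, so $u_n(Y_n)\to0$ in probability by \eqref{split}. By (i), $Z_n(u_n^2)\to0$ in probability, which gives (ii).

Call a marked ray isolated if it branches finitely many times. Let $u^H_n(y)$ be the probability under $\P_{n,y}$ that the traits of some isolated marked ray belong to $H$. This event occurs for an individual if and only if it occurs for one of its children, so $u^H$ is a profile. Let $I_n$ be its indicator for the individual of generation $n$ on the lineage. Then $(u^H_n/u_n)(Y_n)=\E(I_n\mid Y_k,\dots,Y_n)$, and $I_n=\ind_H(Y)$ for large $n$. The dominated form of L\'evy's convergence theorem gives (iii).
\end{proof}

\subsection{Crossing of profiles}

The constant in \eqref{cross} does not accumulate over time.

\begin{Lem}\label{steep}
Let $u$ be a front profile and $v$ any profile. For all $k$ and $x\leq x'$,
\begin{equation}\label{st}
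(u_k-v_k)^+(x)\,(v_k-u_k)^+(x')\leq C_0\,v_k(x)\,u_k(x').
\end{equation}
In particular, with $\epsilon_0=1/(1+\sqrt{C_0})$, one cannot have both $v_k(x)<\epsilon_0u_k(x)$ and $u_k(x')<\epsilon_0v_k(x')$.
\end{Lem}

\begin{proof}
It suffices to treat $u=u^{n,a}$, by downward induction on $k$. For $k=n$ the left side vanishes, since $u_n=\ind_{[a,\infty)}$.

Put $h=u_{k+1}-v_{k+1}$. Then $u_k-v_k=\kappa P_kh$, where $\kappa(x)$ is the slope of the chord of $F_{k,x}$ between $P_ku_{k+1}(x)$ and $P_kv_{k+1}(x)$, or $0$ if these are equal. By concavity, $\kappa P_ku_{k+1}\leq u_k$ and $\kappa P_kv_{k+1}\leq v_k$. With $D_\pm=\{\pm h>0\}$, the left side of \eqref{st} is at most
$$\kappa(x)\kappa(x')\iint_{D_+\times D_-}p_k(x,y)p_k(x',y')h^+(y)h^-(y')\,dy\,dy'.$$
On $\{y<y'\}$ we use the induction hypothesis. On $\{y>y'\}$ we use \eqref{cross} and $h^+(y)h^-(y')\leq u_{k+1}(y)v_{k+1}(y')$, and we exchange the names of $y$ and $y'$. In both cases the new integrand is
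$$C_0\,p_k(x,y)v_{k+1}(y)\,p_k(x',y')u_{k+1}(y').$$
It is integrated over part of $D_+\times D_-$ in the first case and part of $D_-\times D_+$ in the second. These sets are disjoint, so the total is at most $C_0v_k(x)u_k(x')$.
\end{proof}

\begin{Prop}\label{rigid}
Let $u,u'$ be front profiles. There are constants $\alpha,\alpha'\geq0$, not both zero, such that $\alpha'W^u=\alpha W^{u'}$ a.s.\ from every start at which $u$ and $u'$ are finite.
\end{Prop}

\begin{proof}
Fix $\lambda>1/\epsilon_0$ and define a profile $U$ by $W^U=\lambda(W^u+W^{u'})$. Then $u\vee u'\leq U\leq\lambda(u+u')$. We only need to consider the starts where $U$ is finite and positive. Along a $U$-lineage $Y$, the ratios $u/U$ and $u'/U$ converge a.s.\ to limits $\alpha(Y)$ and $\alpha'(Y)$. By Lemma \ref{marks}(ii), $Z_n(\lambda u_n+\lambda u_n'-U_n)\to0$ in probability. So Lemma \ref{marks}(i) gives
$$\alpha(Y)+\alpha'(Y)=1/\lambda\quad\text{a.s.}$$

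We claim that a tail event $H$ has probability $0$ for all these lineages, or probability $1$ for all of them. Otherwise there are sample paths $y\notin H$ and $y'\in H$ along which the limits above hold, and along which Lemma \ref{marks}(iii) holds for $U^H$ and $U^{H^c}$. Exchanging $H$ and $H^c$ if necessary, we may assume that $y_n\leq y_n'$ infinitely often. Exchanging $u$ and $u'$, we may assume that $\alpha(y)>0$. Then
$$\frac{U^H_n}{u_n}(y_n)\to0,\qquad\frac{u_n}{U_n^H}(y'_n)\to\alpha(y')\leq\frac1\lambda<\epsilon_0,$$
which contradicts Lemma \ref{steep}.

Thus $\alpha(Y)$ and $\alpha'(Y)$ are constants which do not depend on the start. Lemma \ref{marks} with $\phi_n=|u_n/U_n-\alpha|$ gives $W^u=\alpha W^U$. Likewise $W^{u'}=\alpha'W^U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If some front profile $v$ is finite and positive at $(0,x_0)$, put $W=W^v$. Otherwise put $W=0$. Let $u$ be a limit point of $u^{n_i,a_i}$. The individuals above $a_i$ in generation $n_i$ have at most $Z_{n_i}([a_i,\infty))$ ancestors in generation $k$. Along the subsequence, this number of ancestors converges in law to $S_k$. So $(S_k)$ is tight and $u$ is finite at $(0,x_0)$. By Proposition \ref{rigid}, $W^u=cW$ for some $c\in[0,\infty)$.

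If $W=0$, take $c_i=0$. Otherwise, for large $i$, we can define $c_i$ by $\P(M_{n_i}<a_i)=\E e^{-c_iW}$, and $c_i\to c$ along the subsequence. We conclude with \eqref{stable}.
\end{proof}

\section{Stationary environments}

Let now $\XX$ be $\ZZ$ or $\R$. The environment $\ee$ is drawn from a probability space $(E,\PE)$, with a measurable measure-preserving action $(T_{n,x})$ of $\ZZ\times\XX$. The law of $N(n,x)$ is a function of $T_{n,x}\ee$. We keep $\P=\P_{0,0}$ for the quenched law and write $\PA$ for the annealed law.

\begin{Ass}\label{A2}
Assumption \ref{A1} holds and $N(n,x)\geq1$. The kernels are $p_n(x,y)=p(y-x)$, where $p$ is within constant factors of a log-concave density. If $s_+$ is the supremum of the support of $p$, then $\limsup\E M_n/n<s_+$ $\PE$-a.s.
\end{Ass}

For $t>0$ we have $\E M_n\leq\frac nt\log\big(C_0\int e^{ty}p(y)dy\big)$, which is finite for small $t$. So the last condition is automatic if $\XX=\R$ or $s_+=\infty$. Otherwise it holds when the mean numbers of children are bounded by a constant less than $1/p(s_+)$.

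\begin{Thm}\label{thm2}
Under Assumption \ref{A2}, for $\PE$-a.e.\ $\ee$ there is a front profile $v$ such that $W=W^v$ satisfies $0<W<\infty$ $\P$-a.s. Every front profile $u$ has $W^u=cW$ $\P$-a.s.\ for some $c\in[0,\infty]$. If $c_n(a)\in[0,\infty]$ is defined by $\P(M_n<a)=\E e^{-c_n(a)W}$, then for every event $\mathcal A$,
$$\sup_a\big|\P(M_n<a;\mathcal A)-\E\big(e^{-c_n(a)W};\mathcal A\big)\big|\longrightarrow0.$$
\end{Thm}

For $\XX=\R$, this says that $-\log c_n(M_n)$ converges in quenched law to $\log W$ plus an independent Gumbel variable. It also identifies the ancestral lineage.

\begin{Cor}\label{anc}
If moreover $\XX=\R$, then for $\PE$-a.e.\ $\ee$, every label $w$ and every event $\mathcal A$,
$$\P(\text{the rightmost individual of generation $n$ descends from }w;\ \mathcal A)\longrightarrow\E\big(W(w)/W;\mathcal A\big),$$
where $W(w)=0$ if $w$ is never born.
\end{Cor}

\begin{proof}[Proof of Theorem \ref{thm2}]
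Let $\bar p$ be the mean of $p$, $\bar M_n=\E M_n$ and $\varrho_n=\E|M_n-\bar M_n|$. We begin as in \cite{DH}. Let $M',M''$ be the maxima in generation $n+1$ of two independent families, started in generation $1$ at independent points with law $p$. Since $M_{n+1}$ is the maximum of $N(0,0)$ copies of $M'$,
$$\bar M_{n+1}\geq\E M'+\tfrac\delta2\,\E|M'-M''|,\qquad\varrho_{n+1}\leq2C_0\,\E|M'-M''|.$$
By stationarity, $\EA M'=\bar p+\EA M_n$. Summing over $n$ gives
\begin{equation}\label{DH}
\sum_{j\leq n}\EE\varrho_j\leq Cn.
\end{equation}

By Fatou's lemma, for a.e.\ $\ee$ there are $\eta>0$ and $s<s_+$ such that
$$\Psi_n=\bar M_n+\eta\sum_{j\leq n}\varrho_j-sn$$
is not bounded below. Its increments are bounded below, because $\bar M_{n+1}\geq\bar M_n+\bar p$. So there are $n_i\to\infty$ such that $\Psi_{n_i+l}\leq\Psi_{n_i-1}$ for $0\leq l\leq i$. Indeed, otherwise $\Psi$ would increase along a sequence with bounded gaps and would be bounded below. Therefore
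\begin{equation}\label{pliss}
\bar M_{n_i+l}-\bar M_{n_i}\leq sl+C,\qquad\sum_{j=0}^l\varrho_{n_i+j}\leq C(l+1)\qquad(l\leq i).
\end{equation}

We claim that $Z_{n_i}([\bar M_{n_i}-D,\infty))$ is tight for each $D$. If not, along a subsequence it exceeds numbers tending to infinity with probability at least some $\eta'>0$. Take $s<s'<s_+$. In $l$ generations, each individual produces a descendant at least $s'l$ to its right, with a probability bounded below in terms of $l$. Hence, along that subsequence and for each $l$,
$$\liminf_i\varrho_{n_i+l}\geq\eta'\big((s'-s)l-D-C\big).$$
Summing over $l$ contradicts \eqref{pliss}.

As in the proof of Theorem \ref{thm1}, the levels $\bar M_{n_i}-D$ give front profiles $u^D$ which are finite at $(0,0)$. Since $\varrho_{n_i}$ is bounded, $u^D_0(0)\to1$ as $D\to\infty$. Let $v$ be one of them with $v_0(0)>0$, and put $W=W^v$. By Proposition \ref{rigid}, $W^{u^D}=c_DW$. It follows that $W>0$ a.s.\ and $c_D\to\infty$.

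Let $u$ be any front profile. Apply Lemma \ref{steep} to $(u,u^D)$ and to $(u^D,u)$. For each $k$, either $u^D_k\geq\epsilon_0u_k$ everywhere or $u_k\geq\epsilon_0u_k^D$ everywhere. One of these holds for infinitely many $k$, hence for all $k$ by \eqref{sub}. If the first holds for some $D$, then $u$ is finite at $(0,0)$ and $W^u=cW$ with $c<\infty$. Otherwise $W^u\geq\epsilon_0c_DW$ for all $D$, so $W^u=\infty$. The uniform convergence follows from \eqref{stable} by extracting subsequences.
\end{proof}

\begin{proof}[Proof of Corollary \ref{anc}]
Let $M_n^w$ be the maximum among the descendants of $w$. For $c>0$, choose $a_n(c)$ with $c_n(a_n(c))=c$. Proposition \ref{rigid} applies at the starts $(|w|,X(w))$. So every limit point $u$ of $u^{n,a_n(c)}$ satisfies $W^u(w)=cW(w)$ for all $w$, a.s. As in \eqref{stable},
$$\P\big(M_n^w<a_n(c_w)\text{ for all }|w|=k;\ \mathcal A\big)\longrightarrow\E\Big(\exp\Big(-\sum_{|w|=k}c_wW(w)\Big);\mathcal A\Big).$$
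Thus the variables $c_n(M_n^w)$ converge jointly to conditionally independent exponential variables with rates $W(w)$. The smallest has index $w$ with probability $W(w)/W$.
\end{proof}

\section{Convergence in law of the maximum}

It remains to determine the scale $c_n(\cdot)$. We do so for the following model.

\begin{Ass}\label{A3}
(a) $\XX=\R$ and $p_n(x,y)=p(y-x)$. Here $p=e^{-V}$, where $V$ is even, convex and $C^2$, with $V'$ and $V''$ bounded.

(b) $\ee=(e_n)_{n\in\ZZ}$ is a sequence of i.i.d.\ \emph{layers}. Each is drawn from a standard Borel probability space with a Borel, measure-preserving and mixing flow $(T_x)_{x\in\R}$. The law of $N(n,x)$ is a Borel function of $T_xe_n$.

(c) $N(n,x)\geq1$, $\P(N(n,x)\geq2)\geq\delta$ and $\E N(n,x)^2\leq C_0$.
\end{Ass}

For instance, $p$ may be the logistic density. Each layer may be a Poisson process, with the reproduction law at $x$ depending on the points within distance one of $x$.

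We put $T_{n,x}\ee=(T_xe_{n+k})_{k\in\ZZ}$, so that Assumption \ref{A2} holds and the flow $(T_{0,x})$ is ergodic. We complete $\PE$, so that suprema over real $x$ are measurable. Let $\mu_n$ be the quenched median of $M_n$. Normalise $W$ by $\E e^{-W}=1/2$, and set
$$\varphi(c)=\E e^{-cW},\qquad\ell_n(y)=-\log c_n(\mu_n+y).$$
Then $\ell_n$ is an increasing bijection of $\R$ with $\ell_n(0)=0$, and
\begin{equation}\label{exact}
\P(M_n-\mu_n\leq y)=\varphi\big(e^{-\ell_n(y)}\big).
\end{equation}

\begin{Thm}\label{main}
Under Assumption \ref{A3}, there is a bounded measurable function $b\geq0$ on $E$, with mean $\theta>0$, such that the following holds. Let $\hat\ee$ have law $\theta^{-1}b\,d\PE$, independently of everything else, and let
$$B(y)=\int_0^yb(T_{0,x}\hat\ee)\,dx.$$
Then $\ell_n$ converges in law to $B$ for the locally uniform topology, jointly with $(e_k)_{k\geq0}$. Consequently $M_n-\mu_n$ converges in law under $\PA$:
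$$\PA(M_n-\mu_n\leq y)\longrightarrow\EA\exp\big(-We^{-B(y)}\big)\qquad(y\in\R).$$
\end{Thm}

The constant $\theta$ is the slope of the polymer free energy at the speed of the front, see Lemma \ref{shape}. The function $b$ is constructed in Lemma \ref{back}. We have $B(y)/y\to\theta$ a.s.\ as $|y|\to\infty$, so the limit is a proper distribution. In a constant environment $B(y)=\theta y$, and we recover \eqref{LS}. By \eqref{exact}, the theorem also gives the limit in law of the quenched distribution function.

The proof compares the two ends of the lineage of an extremal individual. Its beginning shows that $\ell_n$ grows on average at rate at least $\theta$. Its end bounds $\ell_n'$ by a stationary process with mean at most $\theta$. A shear of the environment shows that the limit is stationary, and this forces equality.

Put $L=\sup V'$. Since $p(x+y)\leq e^{L|y|}p(x)$, \eqref{sub} gives
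\begin{equation}\label{har}
u^{n,a-y}_k\leq e^{Ly}u_k^{n,a}\quad(k<n,\ y\geq0),\qquad G_kf(x')\leq C_0e^{L|x-x'|}G_kf(x).
\end{equation}

\subsection{Local densities and speed}

Let $m(i,x)=\E N(i,x)$. The mean measure of $Z_t$ has density
$$z_t(y)=\int\prod_{i<t}m(i,x_i)\,p(x_{i+1}-x_i)\,dx_1\cdots dx_{t-1},\qquad x_0=0,\ x_t=y.$$

\begin{Lem}\label{shape}
The limit $\Lambda(s)=\lim t^{-1}\EE\log z_t(st)$ exists and is concave and differentiable. It has a unique positive zero $s_*$, and $\theta:=-\Lambda'(s_*)>0$. For each $\epsilon>0$, statements (i) and (ii) hold with $\PA$-probability tending to $1$ as $t\to\infty$.

(i) If $\kappa>\max(0,-\Lambda(s))$ and we start with at least $e^{\kappa t}$ individuals, placed anywhere in $[0,1]$, then $Z_t([st,st+1])\geq e^{(\kappa+\Lambda(s)-\epsilon)t}$.

(ii) If $0<s<s_*$ and we start at $(0,0)$, then some unit interval within $\epsilon t$ of $st$ contains $e^{(\Lambda(s)-\epsilon)t}$ individuals of generation $t$.

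Finally, $M_t/t\to s_*$ in $L^1(\PA)$.
\end{Lem}

\begin{proof}
Moving an endpoint by at most $1$ changes $z_t$ by a bounded factor. So $\lambda_t=\EE\log z_t$ satisfies
$$\lambda_{t+t'}(y+y')\geq\lambda_t(y)+\lambda_{t'}(y')-C.$$
Hence $\Lambda$ exists and is midpoint concave, and $\lambda_t(st)\leq t\Lambda(s)+C$. Since $1+\delta\leq m\leq C_0$, the function $\Lambda$ is finite, $\Lambda(0)>0$ and $\Lambda(+\infty)=-\infty$.

We next use the shear of \cite{BD}. Shifting each layer $i$ by $si$ preserves $\PE$, so
$$\lambda_t(st)=\EE\log\int\prod_{i<t}m(i,x_i)\,e^{-V(x_{i+1}-x_i+s)}\,dx_1\cdots dx_{t-1},\qquad x_0=x_t=0.$$
By H\"older's inequality, $\Lambda(s)+\|V''\|_\infty s^2/2$ is convex. So $\Lambda$ is concave and differentiable.

For (i) we may take $\epsilon$ small. Cut time into blocks of a large fixed length $r$, the last one having length less than $2r$. At the end $j$ of each block, keep only the individuals in $[sj,sj+1]$. Each kept individual leaves on average at least $\xi/C$ kept descendants at the end of the next block. Apart from the last block, the variables $\xi$ are i.i.d.\ copies of $z_r(sr)$. They are bounded above and below, and the second moments of the numbers of descendants are bounded. While the kept population is exponentially large in $t$, Chebyshev's inequality shows that each block multiplies it by at least $\xi/(2C)$, except with exponentially small probability. The law of large numbers for $\log\xi$ gives (i) when $r$ is large.

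The total population dominates a Galton--Watson process with mean $1+\delta$ and no deaths. So at time $\lfloor\epsilon't\rfloor$, with high probability, it is exponentially large in $t$. By the first moment bound it lies within $C\epsilon't$ of the origin. Applying (i) to its most crowded unit interval gives (ii) for small $\epsilon'$.

Changing one layer changes $\log z_t(y)$ by at most $\log C_0$. By the bounded differences inequality, with high probability $\log z_t(y)\leq t\Lambda(y/t)+t^{2/3}$ for all $|y|\leq Ct$. Markov's inequality then gives $\PA(M_t\geq st)\to0$ for $s>s_*$. With (ii), $M_t/t\to s_*$ in probability. The first moment bound also gives uniform exponential tails for $M_t/t$.
\end{proof}

\subsection{The beginning of the lineage}

Since $p>0$, the property $0<W<\infty$ passes from $(0,0)$ to almost every start in each later generation, and then by \eqref{add} to every start. Put $v^c_k(x)=1-\E_{k,x}e^{-cW}$. In the same way, a profile which is finite at $(0,0)$ is finite everywhere, and one which equals $1$ at $(0,0)$ equals $1$ everywhere. Theorem \ref{thm2} and Proposition \ref{rigid} therefore give, for a.e.\ $\ee$,
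\begin{equation}\label{fw}
c_n(a_n)\to c\in[0,\infty]\quad\Longrightarrow\quad u^{n,a_n}\to v^c\ \text{ pointwise.}
\end{equation}
Let $y_n$ be the inverse of $\ell_n$. For $s<s'$,
\begin{equation}\label{lip}
\liminf_n\,\big(y_n(s')-y_n(s)\big)\geq(s'-s)/L.
\end{equation}
Indeed, if the difference is at most $y$ along a subsequence, then \eqref{har} and \eqref{fw} give $v^{e^{-s}}\leq e^{Ly}v^{e^{-s'}}$. By Lemma \ref{marks}(ii), $e^{-s}W\leq e^{Ly-s'}W$. In particular $(\ell_n)$ is a.s.\ relatively compact for the locally uniform topology, with $L$-Lipschitz limit points.

Define $A(k,x)$ by
$$\E_{k,x}\exp\big(-e^{-A(k,x)}W\big)=1/2.$$
The front profiles of $T_{k,x}\ee$ are translates of those of $\ee$. So $A$ is a cocycle:
$$A(k+k',x+x')=A(k,x)+A(k',x')\circ T_{k,x}.$$

\begin{Lem}\label{drift}
For $0<\eta<1/2$, the variable $H_\eta=\sup\{|\log c|:\eta\leq\varphi(c)\leq1-\eta\}$ is integrable, and so is each $A(k,x)$. There is $\theta_0\geq\theta$ such that $\EE A(0,x)=\theta_0x$, and $A(0,x)/x\to\theta_0$ a.s.\ as $|x|\to\infty$.
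\end{Lem}

\begin{proof}
The quantiles of $M_n$ of orders $\eta$ and $1-\eta$ are within $\varrho_n/\eta$ of its mean. By \eqref{lip}, $H_\eta\leq(2L/\eta)\liminf\varrho_n$, which is integrable by \eqref{DH}.

We have $P_kf\leq G_kf\leq1-(1-P_kf)^{C_0}$, and the logarithms of $P_kf$ and $1-P_kf$ are $L$-Lipschitz. So there is $\eta$ such that $v^c_k(x)=1/2$, with $k\leq1$ and $|x|\leq1$, implies $\eta\leq v_0^c(0)\leq1-\eta$. Thus $|A(k,x)|\leq H_\eta$ for these $(k,x)$. The cocycle identity and the ergodic theorem give all the assertions except $\theta_0\geq\theta$.

Fix $t$ and let $w$ be the rightmost individual of generation $t$. Its position is independent of the layers $n\geq t$, so $\EA M_n^w=\EA M_t+\EA M_{n-t}$. Since $\EA M_n/n\to s_*$,
\begin{equation}\label{lead}
\liminf_n\EA(M_n-M_n^w)\leq s_*t-\EA M_t=o(t).
\end{equation}
Given $\ee$ and $\F_t$, let $\mu_n^w$ be the median of $M_n^w$. By \eqref{fw}, $\ell_n(\mu_n^w-\mu_n)\to A(t,M_t)$. By \eqref{exact}, $\ell_n(M_n-\mu_n)\geq-\epsilon t$ except with probability $\varphi(e^{\epsilon t})$. Since $M_n\geq M_n^w$, \eqref{lip} shows that the left side of \eqref{lead} is at least
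$$\frac{\epsilon t}L\Big(\frac12\PA\big(A(t,M_t)\leq-2\epsilon t\big)-\EE\varphi(e^{\epsilon t})\Big).$$
Hence $A(t,M_t)\geq-2\epsilon t$ with probability tending to $1$.

Now take the individuals $w'$ provided by Lemma \ref{shape}(ii). By the definition of $A$, each satisfies $W(w')\geq\frac14e^{A(t,X(w'))}$ with conditional probability at least $1/4$, independently. Their sum is at most $W$. So, with probability tending to $1$, one of them has $A(t,X(w'))\leq-(\Lambda(s)-2\epsilon)t$.

By stationarity, $\sup_{|x|\leq Ct}|A(t,x)-A(t,0)-\theta_0x|=o(t)$ in probability. Comparing the two positions and letting $\epsilon\to0$ gives $\theta_0(s_*-s)\geq\Lambda(s)$. Let $s\uparrow s_*$.
\end{proof}

The environment seen from $(n,\mu_n)$ does not have law $\PE$. The next lemma controls the bias. Let
$$\xi_n(a)=\inf\{x:u_0^{n,a}(x)\geq1/2\}.$$
We allow negative generations, and write $\xi_n^*=\inf\{x:u^{0,0}_{-n}(x)\geq1/2\}$, so that $\xi_n(a)=a+\xi_n^*\circ T_{n,a}$.

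\begin{Lem}\label{transport}
(i) For $R_1,R_2\geq0$ and all $n$,
$$\EE\,\mathrm{Leb}\Big\{y:\sup_{x\leq-R_1}A(0,x)<\ell_n(y)<A(0,R_2)\Big\}\leq R_1+R_2.$$
In particular $y_n(s)$ is tight for each $s$, and $M_n-\mu_n$ is tight under $\PA$.

(ii) Given $K$ and $\epsilon$, there is $R$ such that, for large $n$ and every measurable $\Xi:E\times\R\to[0,1]$,
$$\EE\int_{-K}^K\Xi(T_{n,\mu_n+y}\ee,-\mu_n-y)\,dy\leq\epsilon+\EE\int_{|x-\xi_n^*|\leq R}\Xi(\ee,x)\,dx.$$
\end{Lem}

\begin{proof}
For log-concave $p$ the comparison of profiles is exact. Suppose that $h\leq0$ on $(-\infty,z)$ and $h\geq0$ on $(z,\infty)$. Then $P_kh(x)/p(z-x)$ is non-decreasing in $x$, so $P_kh$ changes sign at most once, from negative to positive. Hence this property passes from $u^{n,a}_n-v_n^c$ to $u^{n,a}_0-v_0^c$. Letting $c$ tend to $c_n(a)$ from each side, we get
\begin{equation}\label{sturm}
u_0^{n,a}\leq v_0^{c_n(a)}\ \text{ on }(-\infty,0],\qquad u_0^{n,a}\geq v_0^{c_n(a)}\ \text{ on }[0,\infty).
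\end{equation}
So $\xi_n(\mu_n+y)\in[-R_1,R_2]$ for every $y$ in the set appearing in (i). By stationarity and the change of variable $x=-a$,
$$\EE\int\Xi(T_{n,a}\ee,-a)\ind_{\{-R_1\leq\xi_n(a)\leq R_2\}}\,da=\EE\int\Xi(\ee,x)\ind_{\{-R_1\leq\xi_n^*-x\leq R_2\}}\,dx.$$
Taking $\Xi=1$ gives the inequality in (i). Tightness follows from \eqref{exact}, since $A(0,x)\to\pm\infty$ as $x\to\pm\infty$. For large $R$ and large $n$, \eqref{lip} shows that the set in (i) with $R_1=R_2=R$ contains $[-K,K]$ with probability close to $1$. This gives (ii).
\end{proof}

\subsection{The end of the lineage}

For $k<n$, let
$$\rho_k^{n,a}(x)=-\partial_a\log u_k^{n,a}(x),$$
which belongs to $[0,L]$ by \eqref{har}. We first place the target $(n,a)$ at $(0,0)$ and drop it from the notation. A sequence of starts $(-n_i,x_i)$ with $n_i\to\infty$ is \emph{regular} if
$$\inf_i\,\inf_{x\geq x_i}u_{-n_i}(x)>0\qquad\text{and}\qquad\lim_{r\to\infty}\sup_i\P_{-n_i,x_i}(M_0\geq r)=0.$$
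By \eqref{har}, from any start,
\begin{equation}\label{count}
\P(M_0\geq r)\geq1-\E\exp\big(-e^{-Lr}Z_{-1}(u_{-1})\big).
\end{equation}
So the number $S_{-1}$ of marked individuals in generation $-1$ is tight along a regular sequence.

\begin{Lem}\label{back}
There is a measurable function $b:E\to[0,L]$ such that, for every $\ee$ and every regular sequence, the $u$-lineage $Y$ started at $(-n_i,x_i)$ satisfies
$$\lim_{j\to\infty}\limsup_i\E\big|\rho_{-j}(Y_{-j})-b(\ee)\big|=0.$$
\end{Lem}

\begin{proof}
Let $k\leq-2$. The kernel $Q_k(x,\cdot)$ is stochastically increasing in $x$, because $p$ is log-concave. It is proportional to $p(y-x)p(-x)^{-1}u_{k+1}(y)\,dy$. As $x\to-\infty$, the mass of this measure on any $[-R,\infty)$ stays bounded. Its total mass tends to infinity, by Fatou's lemma: the density tends to $e^{-Ly}u_{k+1}(y)$, which is bounded below on $\R_-$ by \eqref{har}. So $Q_k$ extends continuously to $[-\infty,\infty)$, with $-\infty$ absorbing.

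Differentiating the backward equation gives
$$\rho_k=\gamma_k\,Q_k\rho_{k+1}\quad(k\leq-2),\qquad\rho_{-1}(x)=\gamma_{-1}(x)\,\frac{p(-x)}{\int_{-x}^\infty p}.$$
Here $\gamma_k(x)=zF_{k,x}'(z)/F_{k,x}(z)\leq1$, evaluated at $z=P_ku_{k+1}(x)$. As $x\to-\infty$, $\gamma_k(x)\to1$, so $\rho_k(x)\to L$ by induction. We set $\rho_k(-\infty)=L$ and $u_k(-\infty)=0$.

Let $\mathcal G$ be the set of laws of Markov chains $(Y_k)_{k<0}$ on $[-\infty,\infty)$ with kernels $Q_k$, such that $u_k(Y_k)\to0$ a.s.\ as $k\to-\infty$. Along a regular sequence, the laws of the lineages are tight on this space, because $Y_k\leq M_k$ and $\P(M_k\geq r)\leq2\P(M_0\geq r)$. The lineage branches fewer than $S_{-1}$ times before generation $-1$. By \eqref{split}, $\sum_ku_k(Y_k)$ is therefore tight. Since $u_k$ is comparable to the continuous function $P_ku_{k+1}$, every limit point $\nu$ belongs to $\mathcal G$.

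Let $\nu'\in\mathcal G$. As $u_{-n_i}$ is bounded below on $[x_i,\infty)$, we have $\nu'(Y_{-n_i}<x_i)\to1$. By monotonicity of the kernels, each marginal of $\nu'$ is stochastically smaller than that of $\nu$. Hence $\nu$ is the same for all limit points of all regular sequences.

If $H$ is a tail event at time $-\infty$ with $0<\nu(H)<1$, then $\nu(\cdot\mid H)$ and $\nu(\cdot\mid H^c)$ belong to $\mathcal G$. Both are dominated by their mixture $\nu$, so both equal $\nu$, which is absurd. So this tail is trivial under $\nu$.

The process $(\rho_k(Y_k))_{k<0}$ is a bounded supermartingale. As $k\to-\infty$ it therefore converges $\nu$-a.s.\ to a constant, which we call $b(\ee)$. The function $Q_{-j-1}|\rho_{-j}-b(\ee)|$ is bounded and continuous on $[-\infty,\infty)$, and the stated limit follows.

We put $b(\ee)=0$ if there is no regular sequence. Elsewhere, the graph of $b$ is the projection of a Borel set of triples (environment, regular sequence, limit). So $b$ is universally measurable.
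\end{proof}

We return to the start $(0,0)$ and define
$$\beta_n(y)=\int_0^yb(T_{n,\mu_n+x}\ee)\,dx.$$
We write $u^y$, $\rho^y$, $Y^y$ and $S^y$ for the objects attached to the target $(n,\mu_n+y)$, and put
$$\epsilon_{n,j}(y)=\E\big|\rho^y_{n-j}(Y^y_{n-j})-b(T_{n,\mu_n+y}\ee)\big|.$$
We claim that for each $K$,
\begin{equation}\label{err}
\lim_{j\to\infty}\limsup_n\EE\int_{-K}^K\epsilon_{n,j}(y)\,dy=0.
\end{equation}
Indeed, $\inf_{x\geq0}v_0^c(x)>0$ for every $c>0$, by Lemma \ref{drift} and \eqref{har}. Use also \eqref{lip}, \eqref{sturm} and the tightness of $M_n-\mu_n$. We obtain deterministic $\eta>0$ and $\eta_r\downarrow0$ such that, for large $n$ and with $\PE$-probability as close to $1$ as we wish,
$$\inf_{x\geq0}u^y_0(x)\geq\eta,\qquad\P(M_n\geq\mu_n+y+r)\leq\eta_r\qquad(|y|\leq K,\ r\in\N).$$
Seen from the target, any sequence of starts satisfying these bounds is regular. Apply Lemma \ref{transport}(ii), with $\Xi$ equal to the error divided by $L$ when these bounds hold, and to $0$ otherwise. Lemma \ref{back} and bounded convergence give \eqref{err}.

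\begin{Lem}\label{upper}
(i) For each $K$, $\int_{-K}^K(\ell_n'-\beta_n')^+\to0$ in probability.

(ii) $\EE b\leq\theta$.
\end{Lem}

\begin{proof}
(i) Let $r=n-j$. Differentiate in $y$ the identity
$$\varphi(e^{-\ell_n(y)})=\E\prod_{|w|=r}\big(1-u_r^y(X(w))\big).$$
With $c=e^{-\ell_n(y)}$, we get, for every $k\leq r$,
$$\ell_n'(y)\,\E(cWe^{-cW})=\E\big(\rho_r^y(Y_r^y);\,S_r^y=1\big)\leq\beta_n'(y)\,\P(S_k^y=1)+\epsilon_{n,j}(y).$$
Let $n\to\infty$ and then $k\to\infty$. By \eqref{fw}, Lemma \ref{marks}(ii) and Poisson approximation, $\P(S_k^y=1)-\E(cWe^{-cW})$ tends to $0$. This is uniform for $c$ in compact subsets of $(0,\infty)$, since $v^c$ is monotone in $c$. We conclude with \eqref{lip} and \eqref{err}.

(ii) Fix $d$ and let $-d\leq y\leq0$. The marked individuals for the levels $0$, $y$ and $-d$ form increasing sets. In a tree with at most $K'$ leaves, the uniform choice of children selects each leaf with probability at least $2^{-K'}$. So, for any set $D$ of traits,
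$$\tfrac12\P(Y_r^0\in D)\leq\P(S^{-d}_{n-1}>K')+2^{K'}\P(Y_r^y\in D).$$
The variables $S^{-d}_{n-1}$ are tight under $\PA$, by \eqref{count}. Hence \eqref{err} remains true with $Y^0$ in place of $Y^y$, for $y\in[-d,0]$. Integrating in $y$,
$$\log\frac{u_r^{-d}}{u_r^0}(Y^0_r)-\int_{-d}^0\beta_n'\longrightarrow0$$
in annealed probability, as $n\to\infty$ and then $j\to\infty$. By the ergodic theorem and Lemma \ref{transport}(ii), $d^{-1}\int_{-d}^0\beta_n'\to\EE b$ in probability, as $n\to\infty$ and then $d\to\infty$.

Suppose that $\theta<\kappa<\kappa'<\EE b$, and let $D=\{u_r^{-d}\geq e^{\kappa'd}u_r^0\}$. Take $d$, then $j$, then $n$ large. With $\PA$-probability at least $0.4$, some individual of generation $r$ with trait in $D$ is marked for the level $0$. Thus $\EA(1\wedge Z_r(u_r^0\ind_D))\geq0.4$, and
$$\PA\big(Z_r(u_r^{-d})\geq e^{\kappa'd}/10\big)\geq0.3.$$
By Chebyshev's inequality, $Z_n([\mu_n-d,\infty))\geq e^{\kappa'd}/20$ with probability at least $1/4$. Recall that $M_n-\mu_n$ is tight. So, for all large $d$ and $n\geq n(d)$, with probability at least $1/5$ some unit interval in $[M_n-d,\infty)$ contains $e^{\kappa d}$ individuals of generation $n$.

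These individuals would make the front too fast. Since $\kappa>-\Lambda'(s_*)$, there are $s>s_*$ and $0<\zeta<s-s_*$ with $\kappa\zeta+\Lambda(s)>0$. Take $d=\zeta t$. By Lemma \ref{shape}(i) and the independence of the layers, $M_{n+t}-M_n\geq(s-\zeta)t$ with probability at least $1/6$. Moreover $M_{n+t}-M_n$ is always at least the advance of the family of the rightmost individual of generation $n$, which has the annealed law of $M_t$. Therefore
$$\liminf_n\EA(M_{n+t}-M_n)\geq s_*t+\tfrac16(s-\zeta-s_*)t-\EA|M_t-s_*t|>s_*t$$
for large $t$. This contradicts $\EA M_n/n\to s_*$.
\end{proof}

\subsection{Identification of the limit}

The pairs $(\ell_n,\beta_n)$ are tight in $C(\R)^2$. Fix a subsequence along which they converge to some $(\ell,\beta)$, stably with respect to $\ee^+=(e_k)_{k\geq0}$. By Lemma \ref{transport}(i), $\ell(\pm\infty)=\pm\infty$. By Lemma \ref{upper}(i), $\beta-\ell$ is non-decreasing. Set $y(s)=\sup\{y:\ell(y)\leq s\}$ and
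$$\Theta_s(\ell,\beta)=\big(\ell(y(s)+\cdot)-s,\ \beta(y(s)+\cdot)-\beta(y(s))\big).$$
The next lemma plays the role of a renewal theorem, and its proof is of Choquet--Deny type.

\begin{Lem}\label{stat}
$\Theta_s(\ell,\beta)$ is independent of $\ee^+$, and its law does not depend on $s$.
\end{Lem}

\begin{proof}
For a bounded continuous functional $\Gamma$, let $g(\ee,s)$ be the conditional mean of $\Gamma(\Theta_s(\ell,\beta))$ given $\ee^+$. The map $\Theta_s$ is continuous at $(\ell,\beta)$ for all but countably many $s$. So $\Gamma(\Theta_s(\ell_n,\beta_n))$ converges to $g$ when tested against integrable functions of $(\ee^+,s)$.

Fix $k\geq0$ and $z\in\R$, and let $\tilde\ee$ be obtained from $\ee$ by shifting all the layers $n\geq k$ by $z$. This transformation preserves $\PE$. We mark with a tilde the quantities computed in $\tilde\ee$. We have $\tilde u^{n,a-z}_k(x)=u_k^{n,a}(x+z)$. By \eqref{fw}, if $c_n(a_n)\to c$ then $\tilde c_n(a_n-z)\to e^{\Delta_k}c$, where
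$$\Delta_k=A(k,z)-\tilde A(k,0),\qquad\EE\Delta_k=\theta_0z.$$
The environments $T_{n,a-z}\tilde\ee$ and $T_{n,a}\ee$ both have law $\PE$, and they differ only in the layers before $k-n$. So the corresponding values of $b$ differ by $o(1)$ in $L^1(\PE)$. By Lemma \ref{transport}(ii), the same holds in probability after integration over $a$ in a bounded neighbourhood of $\mu_n$. Passing to the limit,
\begin{equation}\label{cov}
g(\tilde\ee,s)=g(\ee,s+\Delta_k)\qquad\text{for a.e.\ }(\ee,s).
\end{equation}

These transformations generate the shifts of each single layer, so they act ergodically on $\ee^+$. By \eqref{cov}, the closed group of periods of $g(\ee,\cdot)\in L^1_{\rm loc}(\R)$ is therefore a.s.\ constant. We show that it is $\R$.

Take $z>0$ small, and let $v=v^1$. The corresponding profile in $\tilde\ee$ is $\tilde v^{c}$ with $c=e^{\Delta_k}$. In generation $k-1$ it is obtained from $v_k$ by shifting the step by $z$, so it lies between $e^{-Lz}v_{k-1}$ and $e^{Lz}v_{k-1}$. The earlier layers are unchanged. Hence $1-\tilde\varphi(e^{\Delta_k})$ lies between the two numbers
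$$1-\E\prod_{|w|=k-1}\big(1-1\wedge e^{\pm Lz}v_{k-1}(X(w))\big).$$
By \eqref{sub}, they belong to $[e^{-Lz}/2,e^{Lz}/2]$. So $|\Delta_k|\leq\tilde H_{1/4}$, and $(\Delta_k)$ is uniformly integrable. By Lemma \ref{marks}(ii), they tend to $1-\varphi(e^{\pm Lz})$ as $k\to\infty$.

The environments $\tilde\ee$ and $\ee$ have the same law and the same first $k$ layers. So $\tilde\varphi\to\varphi$ and $g(\tilde\ee,\cdot)\to g(\ee,\cdot)$ in probability as $k\to\infty$. Let $\Delta$ be a stable limit point of $\Delta_k$. Then $|\Delta|\leq Lz$, $\EE\Delta=\theta_0z>0$, and $\Delta$ is a period of $g(\ee,\cdot)$ by \eqref{cov}.

Thus there are arbitrarily small non-zero periods, and $g(\ee,\cdot)$ is a.e.\ constant. By \eqref{cov} and ergodicity, this constant does not depend on $\ee$. Since $s\mapsto\Theta_s(\ell,\beta)$ is right-continuous, the conclusion holds for every $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
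By Lemma \ref{stat}, the non-decreasing processes $y(s)$ and $D(s)=\beta(y(s))-s$ have stationary increments. So they have no fixed discontinuity. In particular $y(0)=0$ and $\Theta_0(\ell,\beta)=(\ell,\beta)$ a.s. By the ergodic theorem, $y(s)/s$ converges a.s.\ to some $\bar y$ as $s\to\infty$.

Take $R_1=0$ in Lemma \ref{transport}(i), let $n\to\infty$, divide by $R_2$ and let $R_2\to\infty$. Fatou's lemma gives
$$\theta_0\,\EE\bar y\leq1.$$

Let $B_{\ee}(y)=\int_0^yb(T_{0,x}\ee)\,dx$, and let $\chi$ be uniform on $[0,1]$ and independent. By Lemma \ref{transport}(ii), the law of $\beta(\chi+\cdot)-\beta(\chi)$ is absolutely continuous with respect to the law of $B_\ee$ under $\PE$. Indeed, the bound passes to the limit for open sets, and then extends to Borel sets by regularity. So $\beta$ has a.s.\ the same ergodic averages as $B_\ee$. In particular $\beta(y)/y\to\EE b$, and $D(s)/s\to\bar y\,\EE b-1$. By the ergodic theorem, Lemma \ref{upper}(ii) and Lemma \ref{drift},
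$$0\leq\EE D(1)=\EE\bar y\;\EE b-1\leq\frac\theta{\theta_0}-1\leq0.$$
Hence $\EE b=\theta=\theta_0$ and $D=0$. Since $\beta-\ell$ is monotone, $\ell=\beta$.

It remains to find the law of $\beta$. For bounded continuous $\Gamma$ we have, a.s.\ as $S\to\infty$,
$$\frac1S\int_0^S\Gamma\big(\beta(y(s)+\cdot)-s\big)\,ds=\frac1S\int_0^{y(S)}\Gamma\big(\beta(y+\cdot)-\beta(y)\big)\,d\beta(y)\longrightarrow\frac{\EE\big(b(\ee)\Gamma(B_\ee)\big)}\theta.$$
By Lemma \ref{stat}, the left side has mean $\EE\Gamma(\beta)$ for every $S$. So $\ell=\beta$ has the law of $B$, and it is independent of $\ee^+$. This does not depend on the subsequence. The last assertion of the theorem follows from \eqref{exact}.
\end{proof}

\subsection{Perspectives}

The bound on $V'$ enters mainly through \eqref{har}. For Gaussian or nearest-neighbour steps we prove Theorem \ref{thm2}, but not Theorem \ref{main}. On the lattice, the shear used in Lemmas \ref{shape} and \ref{stat} would also need a substitute. Our method locates the median only as $\mu_n=s_*n+o(n)$. It is natural to expect that its fluctuations with the environment are of the same order as those of the polymer free energy.

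\end{document}
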